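\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\g}{\mathbf g}
\newcommand{\Rc}{{\rm Rc}}
\newcommand{\FS}{{\rm FS}}
\newcommand{\AdS}{{\rm AdS}}
\newcommand{\NH}{{\rm NH}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
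\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Multi-black holes in $\AdS_5$]{Supersymmetric multi-black holes in $\AdS_5$: Existence in the case of small horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Supersymmetric solutions of $5$-dimensional minimal gauged supergravity are governed by an 8th order PDE for the potential of a K\"ahler surface. We treat this PDE as an analogue of the constant scalar curvature equation, as Apostolov--Lahdili--Lee \cite{ALL} did for the 6th order PDE of Bismut Ricci flat pluriclosed $3$-folds. We show that the Bergman metric of the ball in $\C^2$ deforms to a solution with conical singularities at any prescribed finite set of points. This yields, for every $N$, supersymmetric spacetimes containing $N$ black holes. They are asymptotically globally $\AdS_5$, have no source at the conformal boundary, and are smooth and stably causal outside the horizons. Each horizon has the Gutowski--Reall near-horizon geometry, and the fields extend to it with regularity $C^{0,\gamma}\cap W^{1,2}$, where $\gamma<1$ can be taken arbitrarily close to $1$ if the black holes are small. For horizons of this regularity, this answers a question of Lucietti--Ovchinnikov.
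\end{abstract}

\maketitle

\section{Introduction}
Supersymmetric black holes in anti-de Sitter (AdS) space are a main testing ground for holography, and their classification is a long-standing problem (see e.g. \cite{GR,KLR,LO,LNO}). The simplest theory in which they occur is $5$-dimensional \emph{minimal gauged supergravity}. With the AdS radius set to $1$, a solution is a Lorentzian $5$-manifold $(M,\g)$ with a $1$-form $A$ such that $F=dA$ satisfies
\begin{equation}\label{field}
{\rm Ric}_{ab}+4\g_{ab}=\tfrac32F_{ac}F_b{}^c-\tfrac14F_{cd}F^{cd}\g_{ab},\qquad d*F+F\wedge F=0.
\end{equation}
It is \emph{supersymmetric} if it carries a non-zero Killing spinor in the sense of \cite[(2.3)]{CLM}. The known supersymmetric black holes of this theory which are asymptotic to global $\AdS_5$ are those of Gutowski--Reall \cite{GR} and their generalization by Chong--Cveti\v c--L\"u--Pope \cite{CCLP}. All of them have a connected horizon.

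Without a cosmological constant, supersymmetric black holes are described by harmonic functions and can be superposed at will. No such linear structure is available for \eqref{field}, and Lucietti--Ovchinnikov \cite{LO} asked:
\begin{center}\emph{Are there multi-black holes in $\AdS_5$?}\end{center}
The results obtained so far have been rigidity theorems. Uniqueness holds under $SU(2)$ symmetry \cite{LO}, and under toric symmetry of Calabi type \cite{LNO}. The latter paper also describes the singular part of the potential of a hypothetical toric multi-black hole, leaving existence open. In four dimensions, there are probe computations \cite{ADP,MT}, time-dependent solutions \cite{CK}, a construction to first order in the interaction \cite{CL}, and numerical binaries held apart by an electric field imposed at the conformal boundary \cite{BS}.

\bigskip
The question can be phrased in K\"ahler geometry, by the following result of Gauntlett--Gutowski. We state it in the form given in \cite[Sec.~2]{CLM}.
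\begin{thm}\label{thm:reduction}\cite{GG}
Let $(g,\omega)$ be a K\"ahler metric on a simply connected domain $S\subset\C^2$, with scalar curvature $R$, Ricci tensor $\Rc$ and Ricci form $\rho=dP$. Put
\begin{equation}\label{Xi}
\Xi(\omega):=\frac1{48}\left[R\rho+\left(\frac12\Delta R-\frac23\|\Rc\|^2+\frac{R^2}{12}\right)\omega\right],
\end{equation}
where $\Delta=\delta d$. Suppose $\sigma$ is a real $1$-form on $S$ and
\begin{equation}\label{PDE}
(d\sigma)^{1,1}=\Xi(\omega),\qquad R<0.
\end{equation}
Then
\begin{equation}\label{lift}
\g=-f^2(dt+\sigma)^2+f^{-1}g,\qquad A=f(dt+\sigma)+\tfrac13P,\qquad f:=-24/R,
\end{equation}
is a supersymmetric solution of \eqref{field} on $M=\R\times S$, suitably oriented.
\end{thm}
Applying $dd^c$ to \eqref{PDE} gives the scalar equation of Cassani--Lorenzen--Martelli \cite[(2.18)]{CLM},
\begin{equation}\label{scalar}
\delta\delta\nabla^-dR+\frac23\Delta\left(\frac{R^2}{2}-\|\Rc\|^2\right)=0,
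\end{equation}
where $\delta\delta\nabla^-d$ is the Lichnerowicz operator. It has order $8$ in the K\"ahler potential.

Our starting point is the resemblance between \eqref{scalar} and the equation
\[\Delta R+\tfrac12R^2-\|\Rc\|^2-\|\theta\|^2=0,\]
with $\theta$ a harmonic primitive $(1,1)$-form, which describes Bismut Ricci flat pluriclosed $3$-folds. Apostolov--Lahdili--Lee \cite{ALL} showed that the latter can be handled like the equation for K\"ahler metrics of constant scalar curvature (cscK). It is variational, its linearization is self-adjoint and elliptic, and its solutions can be deformed by the method of LeBrun--Simanca \cite{LS}, with the auxiliary form controlled by a Green operator. Equation \eqref{scalar} belongs to the same family: its two terms are formally the gradients of the Calabi energy and of the Chen--Tian energy $E_2$ \cite{CT}. We therefore apply this deformation strategy to \eqref{PDE}, in place of a symmetry ansatz. Let $B\subset\C^2$ be the unit ball and $\omega_0=-\frac14dd^c\log(1-|z|^2)$ the Bergman metric, which corresponds to $\AdS_5$. Our first result is the following.

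\begin{thm}\label{thm:main1}
Let $p_1,\dots,p_N\in B$ be distinct points, $m_1,\dots,m_N>0$ and $\gamma\in(\frac12,1)$. Put $S:=B\setminus\{p_1,\dots,p_N\}$ and $\mu_j:=\eps m_j$. For every sufficiently small $\eps>0$, there is a smooth solution $(\omega,\sigma)$ of \eqref{PDE} on $S$ such that
\begin{enumerate}
\item $|\omega-\omega_0|_{\omega_0}=O(1-|z|^2)$ near $\partial B$;
\item in suitable holomorphic coordinates $w$ centred at $p_j$, $\omega$ equals the cone metric $\frac14dd^c|w|^{2+6\mu_j}$ up to a relative error $O(|w|^{2\gamma})$.
\end{enumerate}
\end{thm}
No balancing condition is imposed on the points. In the spacetime \eqref{lift}, each conical point becomes a horizon:

\begin{thm}\label{thm:main2}
For small $\eps$, the solution constructed in Theorem~\ref{thm:main1} defines a smooth supersymmetric solution $(\g,A)$ of \eqref{field} on $M=\R\times S$ with the following properties.
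\begin{enumerate}
\item[(a)] It is asymptotically globally $\AdS_5$. More precisely, in suitable coordinates and gauge near infinity,
\[\g=ds^2-\cosh^2\!s\,dt^2+\sinh^2\!s\,g_{S^3}+O(e^{-4s}),\qquad A=O(e^{-3s}),\]
where the errors are measured in a static orthonormal frame, and the same bounds hold for all derivatives.
\item[(b)] The Killing field $\partial_t$ and the $1$-form $dt$ are everywhere timelike. In particular, $M$ has no closed causal curves.
\item[(c)] One can attach to $M$, over each $p_j$, a boundary $\mathcal H_j\cong\R\times S^3$ to which $\g$ extends as a Lorentzian metric of class $C^{0,\gamma}\cap W^{1,p}_{\rm loc}$ for all $p<1/(1-\gamma)$. In a suitable gauge, $A$ extends with the same regularity. All scalar polynomial curvature invariants are bounded near $\mathcal H_j$.
\item[(d)] $\mathcal H_j$ is a degenerate Killing horizon of $\partial_t$. Its near-horizon geometry is that of the Gutowski--Reall black hole of area $2\pi^2\mu_j^{3/2}(1+\frac34\mu_j)^{1/2}$. Every point of $M$ can be joined to infinity by a future-directed timelike curve, and no future-directed causal curve enters $M$ from $\mathcal H_j$.
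\end{enumerate}
\end{thm}
We know of no earlier existence result for multi-black holes with these asymptotics. The construction escapes \cite{LO,LNO} because, for $N\ge2$, the surface $S$ has neither $SU(2)$ nor toric symmetry. In general it has no continuous symmetry at all (see Remark~\ref{r:moduli}).

Theorem~\ref{thm:main2} has three limitations. The black holes are small. We do not solve the equations behind the horizons. Most importantly, we do not claim that the horizons are smooth, or that tidal forces on them are bounded. Some loss of regularity is to be expected, since $5$-dimensional multi-black hole horizons already fail to be smooth in the asymptotically flat case \cite{CR,Candlish}, and non-integer exponents are typical for extremal horizons in AdS \cite{HKS}. Whether there are multi-black holes in $\AdS_5$ with \emph{smooth} horizons remains open.

\bigskip
The proof rests on the fact that the linearization of \eqref{scalar} at $\omega_0$ is a multiple of $\Delta^2(\Delta-4)(\Delta+12)$ (see Proposition~\ref{p:linearization}). Near the $p_j$ we use weighted spaces enlarged by finitely many parameters, as is customary in cscK gluing \cite{AP}. These parameters all turn out to be changes of holomorphic coordinates or of K\"ahler potential, which is why the points are unconstrained. Two difficulties arise at infinity. First, $4$ is the bottom of the $L^2$ spectrum of $\Delta$, so we invert $\Delta-4$ by means of its explicit kernel. Second, $B$ carries an infinite dimensional space of $L^2$ harmonic $(1,1)$-forms. These obstruct solving for $\sigma$ without changing the conformal boundary, and we absorb them into $\omega$ (see Proposition~\ref{p:linear}).

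\section{The model solutions: $\AdS_5$ and the Gutowski--Reall black holes}
We write $d^c=i(\bar\partial-\partial)$ and $\Delta=d\delta+\delta d$, and denote by $\Lambda$ the trace with respect to the K\"ahler form. Thus $\Lambda\omega=2$, and for a function $u$ we have $\Lambda dd^cu=-\Delta u$ and $\delta d^cu=0$. With the complex orientation, the primitive $(1,1)$-forms are the anti-self-dual forms. We take $P=-\frac12d^c\log(\omega^2/\omega_{\rm euc}^2)$. By \eqref{Xi}, for a constant $a>0$,
\begin{equation}\label{scaling}\Xi(a\omega)=a^{-1}\Xi(\omega).\end{equation}

Let $\eta=\eta_1:=d^c\log|z|$, and complete it to an $SU(2)$-invariant orthonormal coframe $\eta_1,\eta_2,\eta_3$ of $S^3$. Then $g_\FS=\eta_2^2+\eta_3^2$ is the Fubini--Study metric of curvature $4$, and $d\eta=2\omega_\FS$ with $\omega_\FS=\eta_2\wedge\eta_3$. For $\mu\ge0$, put
\[c:=1+3\mu,\qquad x:=\frac{c|z|^{2c}}{1-|z|^{2c}},\]
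and define on $B\setminus\{0\}$
\begin{equation}\label{GR}
\omega_\mu:=-\tfrac14dd^c\log(1-|z|^{2c})=\tfrac12d(x\eta),\qquad \sigma_\mu:=\Big(x+3\mu+\frac{3\mu^2}{2x}\Big)\eta.
\end{equation}
As $dx=2x(x+c)\,d\log|z|$, the K\"ahler metric is
\[g_\mu=\frac{dx^2}{4x(x+c)}+x(x+c)\eta^2+xg_\FS.\]
For $\mu>0$, this is the black hole of \cite{GR} written in holomorphic coordinates.

\begin{lemma}\label{l:GR}
We have $d\sigma_\mu=\Xi(\omega_\mu)$, $f_\mu=x/(x+\mu)$, and $f_\mu^3|\sigma_\mu|^2_{g_\mu}\le1-(x+c)^{-1}$.
\end{lemma}
\begin{proof}
From $\omega_\mu^2/\omega_{\rm euc}^2=x^2(x+c)|z|^{-4}$ we get $P=-3(x+2\mu)\eta$. Put $q=\mu/x$. In the basis $(\frac12dx\wedge\eta,\,x\omega_\FS)$, the Ricci form has components $(-6,-6-12q)$. Hence
\[R=-24(1+q),\qquad\|\Rc\|^2=144(1+2q+2q^2).\]
For $u=u(x)$ we have $\Delta u=-\frac4x(x^2(x+c)u')'$, so $\Delta q=4q$. By \eqref{Xi}, $\Xi(\omega_\mu)$ has components $(2-3q^2,\,2+6q+3q^2)$, and so does $d\sigma_\mu$. Finally,
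\[1-f_\mu^3|\sigma_\mu|^2=\frac{(x+\mu)^3+\mu^3x+\frac34\mu^4}{(x+\mu)^3(x+c)}.\qedhere\]
\end{proof}

For $\mu=0$, let $s$ be the $g_0$-distance to the origin and put
\[y:=1-|z|^2=\cosh^{-2}s.\]
Then $x=\sinh^2s$, $\sigma_0=-\frac12d^c\log y$ and $|\sigma_0|_{g_0}=|z|$. Formula \eqref{lift} gives $A=dt$ and
\begin{equation}\label{AdS}
\g_\AdS=ds^2-\cosh^2\!s\,dt^2+\sinh^2\!s\,\big((\eta-dt)^2+g_\FS\big).
\end{equation}
Rotating $S^3$ by $e^{-it}$ brings this to the usual static form of global $\AdS_5$.

\section{The linearization of the 8th order PDE}
From now on, $\Delta$, $\delta$, $\Lambda$, $\nabla$ and all norms refer to $g_0$, unless indicated otherwise.

\subsection{The linearized operator}
\begin{prop}\label{p:linearization}
The derivative of $\Xi$ at $\omega_0$ in the direction of a closed real $(1,1)$-form $\beta$ is
\begin{equation}\label{DXi}
D\Xi(\beta)=\tfrac1{96}\big((\Delta-4)(\Delta+12)\Lambda\beta\big)\omega_0+\tfrac14dd^c\Lambda\beta-\beta.
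\end{equation}
In particular, with $\cP:=\Delta(\Delta-4)(\Delta+12)$,
\begin{equation}\label{DXi-u}
D\Xi(dd^cu)=-\tfrac1{96}(\cP u)\omega_0-dd^c\big(u+\tfrac14\Delta u\big).
\end{equation}
\end{prop}
\begin{proof}
At $\omega_0$ we have $\rho=-6\omega_0$, $R=-24$ and $\|\Rc\|^2=144$, so the expression in round brackets in \eqref{Xi} equals $-48$. The variations of $\rho$ and $R$ are
\begin{equation}\label{variations}
\dot\rho=-\tfrac12dd^c\Lambda\beta,\qquad\dot R=(\Delta+12)\Lambda\beta.
\end{equation}
Since $g_0$ is Einstein, $\|\Rc\|^2$ has the same first variation as $R^2/4$, namely $-12\dot R$. Therefore
\[48\,D\Xi(\beta)=-6\dot R\,\omega_0-24\dot\rho+\big(\tfrac12\Delta\dot R+8\dot R-4\dot R\big)\omega_0-48\beta.\qedhere\]
\end{proof}

\begin{rmk}\label{r:Green}
By the proof of Lemma~\ref{l:GR}, $(4\pi^2\sinh^2s)^{-1}$ is a fundamental solution of $\Delta-4$. Up to a constant, it is also the $\mu$-derivative at $\mu=0$ of the scalar curvature of \eqref{GR}. Thus a small black hole is, to first order, a point source for $\Delta-4$.
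\end{rmk}

\subsection{Green operators on weighted spaces}
Fix $p_j,m_j,\gamma$ as in Theorem~\ref{thm:main1}, and $\alpha\in(0,1)$. Choose biholomorphisms $w_j:B\to B$ with $w_j(p_j)=0$. They are isometries of $g_0$. Choose $r_0>0$ so small that the sets $\{|w_j|\le3r_0\}$ are disjoint and
\begin{equation}\label{r0}|z|+2|w_j|<1\quad\text{on }\{|w_j|\le3r_0\}.\end{equation}
Let $U_j:=\{|w_j|<r_0\}$, and let $\chi_j$ be a cut-off function equal to $1$ on $U_j$ and supported in $\{|w_j|<2r_0\}$. Let $r$ be a positive smooth function on $S$ which equals $|w_j|$ on $U_j$ and $1$ near $\partial B$.

\begin{defn}
A tensor on $S$ belongs to $C^{k,\alpha}_{m,\nu}$ if its scale-invariant $C^{k,\alpha}$ norm on the $g_0$-ball with centre $z$ and radius $c_0r(z)$ is at most $Cr(z)^my(z)^\nu$ for all $z\in S$. Here $c_0>0$ is small and fixed, and the norm is the best constant $C$. We put
\begin{align*}
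\cW&:=\big\{\psi\in C^{8,\alpha}_{2\gamma+2,\,1}\ \big|\ d(\psi/y)\in C^{7,\alpha}_{2\gamma+1,\,1/4}\big\},\\
\cY&:=\big\{\text{real $(1,1)$-forms in }C^{2,\alpha}_{2\gamma-4,\,5/4}\big\}.
\end{align*}
\end{defn}
The form $d\log y$ is bounded with all its derivatives, and $\Delta y=4y+4y^2$. Hence
\begin{equation}\label{conjugate}
(\Delta-4)(y\tilde u)=y\big(\Delta\tilde u-2\langle d\log y,d\tilde u\rangle+4y\tilde u\big).
\end{equation}
In particular, $\Delta-4$ maps $\cW$ boundedly into $C^{6,\alpha}_{2\gamma,\,5/4}$.

The $L^2$ spectrum of $\Delta$ on $(B,g_0)$ is $[4,\infty)$ on functions and $[1,\infty)$ on $1$-forms \cite[Thms.~2.2 and 2.4]{CP}. Let $\G_0$ and $\G_{12}$ be the $L^2$ inverses of $\Delta$ and $\Delta+12$ on functions, and $\G^1$ the $L^2$ inverse of $\Delta$ on $1$-forms. Let $\G_{-4}$ be the integral operator with kernel $(4\pi^2\sinh^2\mathsf d)^{-1}$, where $\mathsf d=\mathsf d(z,z')$ is the $g_0$-distance.

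\begin{lemma}\label{l:Green}
Let $\phi\in C^{k,\alpha}_{m,\,5/4}$ with $-4<m<-2$.
\begin{enumerate}
\item If $\G$ is one of $\G_0,\G_{12},\G^1$, then $\G\phi\in C^{k+2,\alpha}_{m+2,\,5/4}$.
\item The function $u=\G_{-4}\phi$ satisfies $u\in C^{k+2,\alpha}_{m+2,\,1}$ and $d(u/y)\in C^{k+1,\alpha}_{m+1,\,1/4}$.
\end{enumerate}
These maps are bounded, and they solve the corresponding equations on $B$ in the sense of distributions. If instead $\phi$ is a compactly supported distribution, the same decay holds near $\partial B$, for all derivatives.
\end{lemma}
\begin{proof}
Near the diagonal all four kernels are $O(\mathsf d^{-2})$. As $-4<m<-2$, this gives the bound $O(r^{m+2})$ near the $p_j$. By the Schauder estimates, it remains to prove pointwise bounds near $\partial B$.

Recall that $\cosh^2\mathsf d=|1-\langle z,z'\rangle|^2/(y(z)y(z'))$, and that the volume form of $g_0$ is $y^{-3}$ times the Euclidean one. We use the Forelli--Rudin estimate \cite[Prop.~1.4.10]{Rudin}: for $a>-1$,
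\begin{equation}\label{FR}
\int_B\frac{y(z')^a\,dz'}{|1-\langle z,z'\rangle|^{3+a+a'}}=\begin{cases}O(y(z)^{-a'})&\text{if }a'>0,\\O(1)&\text{if }a'<0.\end{cases}
\end{equation}
Taking $a=b-\frac74$ and $a'=b-\frac54$ gives
\begin{equation}\label{convolution}
\int_B(\cosh\mathsf d)^{-2b}\,y^{5/4}\,d{\rm vol}_{g_0}=\begin{cases}O(y^{5/4})&\text{if }b>5/4,\\O(y)&\text{if }b=1.\end{cases}
\end{equation}

(1) We bound the kernel $K$ of $\G=D^{-1}$ by a standard argument (cf. \cite[Ch.~I]{Biquard}). Away from the origin, $K_0=K(\cdot,0)$ is in $L^2$ and solves $DK_0=0$. Since $D\ge1$, every bounded Lipschitz function $\varphi$ vanishing near $0$ satisfies
\[\|\varphi K_0\|_{L^2}^2\le\langle D(\varphi K_0),\varphi K_0\rangle=\int|d\varphi|^2|K_0|^2.\]
Take $\varphi=\min(e^{2s/3},L)$ for $s\ge1$ and let $L\to\infty$. This shows that $e^{2s/3}K_0$ is in $L^2$ on $\{s\ge1\}$. By $U(2)$-equivariance, $|K_0|$ is radial. The sphere of radius $s$ contains the centres of at least $C^{-1}e^{4s}$ disjoint unit balls. Interior estimates therefore give $|K|\le Ce^{-8\mathsf d/3}$ for $\mathsf d\ge1$, and the same bound for all derivatives in either variable. Now apply \eqref{convolution} with $b=4/3$.

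(2) Write $\sinh^{-2}\mathsf d=\cosh^{-2}\mathsf d+(\sinh\mathsf d\cosh\mathsf d)^{-2}$, and accordingly $u=u_1+u_2$. By \eqref{convolution}, $u_1=O(y)$, while $u_2$ and $du_2$ are $O(y^{5/4})$. The kernel of $u_1/y$ is a constant multiple of $y(z')|1-\langle z,z'\rangle|^{-2}$. Moreover,
\[|d_z\langle z,z'\rangle|^2=Cy(z)\big(|z'|^2-|\langle z,z'\rangle|^2\big)\le2Cy(z)\,|1-\langle z,z'\rangle|.\]
By \eqref{FR}, near $\partial B$,
\[|d(u_1/y)|\le Cy^{1/2}\int_B\frac{y(z')^{-3/4}\,dz'}{|1-\langle z,z'\rangle|^{5/2}}\le Cy^{1/4}.\]
For the higher derivatives, use \eqref{conjugate} and apply the Schauder estimates on unit balls to $u/y$ minus its value at the centre.

For the last assertion, case (1) follows from the bounds on $K$. In case (2), the function $y(z)^{-1}\sinh^{-2}\mathsf d$ is smooth up to $z\in\partial B$ when $z'$ stays in a compact set. Its covariant derivatives in $z$ are therefore $O(y^{1/2})$.
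\end{proof}

\subsection{Solving the linearized equation}
\begin{prop}\label{p:linear}
To each $\Theta\in\cY$ one can assign, linearly and boundedly,
\begin{itemize}
\item a co-closed $1$-form $\xi'\in C^{3,\alpha}_{2\gamma-3,\,5/4}$;
\item a smooth closed primitive $(1,1)$-form $h$ on $B$ which is $O(y^{5/4})$ with all derivatives;
\item a function $u$ and real polynomials $T_j(w_j,\bar w_j)$ of degree $\le3$ with $u-\sum\chi_jT_j\in\cW$,
\end{itemize}
such that the forms
\begin{equation}\label{linear-solution}
\beta:=dd^cu-h,\qquad\varsigma:=-\xi'-d^c\big(u+\tfrac14\Delta u\big)
\end{equation}
satisfy $D\Xi(\beta)-(d\varsigma)^{1,1}=\Theta$ on $S$.
\end{prop}
\begin{proof}
Let $\Theta^-$ be the primitive part of $\Theta$. Since $2\gamma-4>-3$, the distribution $\delta\Theta^-$ on $B$ coincides with the pointwise codifferential, which lies in $C^{1,\alpha}_{2\gamma-5,\,5/4}$. Put
\[\xi':=2\G^1\delta\Theta^-,\qquad h:=\Theta^--(d\xi')^-.\]
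By Lemma~\ref{l:Green}, $\xi'$ lies in the stated space. We have $\Delta\delta\xi'=2\delta\delta\Theta^-=0$ on $B$, and $\delta\xi'\to0$ at $\partial B$. Hence $\delta\xi'=0$. It follows that
\[\delta(d\xi')^-=\tfrac12\delta d\xi'=\delta\Theta^-,\]
that is, $\delta h=0$ on $B$. Being anti-self-dual, $h$ is also closed. It is thus harmonic, and its smoothness and decay follow from interior estimates. We have obtained
\begin{equation}\label{Hodge}
\Theta=(d\xi')^{1,1}+\lambda\omega_0+h,\qquad\lambda\in C^{2,\alpha}_{2\gamma-4,\,5/4}.
\end{equation}

Put $u:=-96\,\G_{-4}\G_0\G_{12}\lambda$, so that $\cP u=-96\lambda$ on $B$. By Lemma~\ref{l:Green}, applied three times with $m=-3$, $u$ satisfies near $\partial B$ the bounds defining $\cW$. Near $p_j$ we use a parametrix of the 6th order elliptic operator $\cP$. The fourth derivatives of its kernel are $O(|w-w'|^{-2})$. Since $\gamma<1$, we get
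\[|\nabla^4u|\le C\|\Theta\|\Big(1+\int_{|w'|<1}|w-w'|^{-2}|w'|^{2\gamma-4}\,dw'\Big)\le C\|\Theta\|\,r^{2\gamma-2}.\]
As $2\gamma-2>-1$, integration shows that $u$ is $C^3$ at $p_j$, and that $u-T_j=O(r^{2\gamma+2})$ for its cubic Taylor polynomial $T_j$. The rescaled Schauder estimates for $\cP(u-T_j)=-96\lambda-\cP T_j$ then give $u-\sum\chi_jT_j\in\cW$.

Finally, Proposition~\ref{p:linearization} gives $D\Xi(\beta)=\lambda\omega_0+h-dd^c(u+\frac14\Delta u)$, and we conclude by \eqref{Hodge}.
\end{proof}

\section{Solutions with conical points: Proof of Theorem~\ref{thm:main1}}

\subsection{The ansatz}
Let $\cX$ be the Banach space of quadruples $X=(\tau,\psi,\zeta,\xi)$, where:
\begin{itemize}
\item $\tau=(\tau_j)$ is an $N$-tuple of holomorphic polynomial maps $\C^2\to\C^2$ of degree $\le2$ with $\tau_j(0)=0$;
\item $\psi\in\cW$;
\item $\zeta\in C^{6,\alpha}_{0,\,5/4}$ is a closed real $(1,1)$-form vanishing on each $U_j$;
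\item $\xi\in C^{3,\alpha}_{2\gamma-3,\,5/4}$ is a real $1$-form.
\end{itemize}
For small $X$ and small $\eps\ge0$, put $\mu_j=\eps m_j$, $c_j=1+3\mu_j$, $\Phi_j:=w_j+\tau_j(w_j)$, and
\[\kappa:=\frac14\sum_j\chi_j\log\frac{1-|w_j|^2}{1-|\Phi_j|^{2c_j}},\qquad W:=\prod_j|w_j|^{12\mu_j\chi_j}.\]
We define
\begin{equation}\label{ansatz}
\begin{split}
\omega&:=\omega_0+dd^c(\kappa+W\psi)+\zeta,\\
\sigma&:=\sigma_0+2d^c\kappa+\sum_j\chi_j\Phi_j^*(\sigma_{\mu_j}-x\eta)-2d^c\psi+\xi,\\
\cF_\eps(X)&:=\Xi(\omega)-(d\sigma)^{1,1},
\end{split}
\end{equation}
where in the $j$th summand $x$ is formed with $c=c_j$. The factor $W$ makes the target space of $\cF_\eps$ independent of $\eps$.

The form $\sigma_0-w_j^*\sigma_0$ is closed, so it equals $dt_j$ for a smooth function $t_j$ on $B$. On $U_j$, the ansatz then reads
\begin{equation}\label{local}
\omega=\Phi_j^*\omega_{\mu_j}+dd^c(r^{12\mu_j}\psi),\qquad\sigma=\Phi_j^*\sigma_{\mu_j}+dt_j+(\xi-2d^c\psi).
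\end{equation}

\begin{lemma}\label{l:uniform}
On a fixed ball about $0$ in $\cX$, and for small $\eps$, $\cF_\eps$ is a smooth map into $\cY$. With $C$ independent of $\eps$, it satisfies
\[\|\cF_\eps(0)\|\le C\eps,\qquad\|D\cF_\eps(0)-D\cF_0(0)\|\le C\eps,\qquad\|D^2\cF_\eps\|\le C.\]
\end{lemma}
\begin{proof}
On a compact subset of $S$, \eqref{ansatz} depends smoothly on $(\eps,X)$, and $\cF_0(0)=0$. It remains to consider the ends.

Near $\partial B$, $\cF_\eps$ does not depend on $\eps$, and $\beta:=\omega-\omega_0=dd^c\psi+\zeta$ is $O(y)$ in $C^{6,\alpha}$. Let
\[\cQ(\beta):=\Xi(\omega_0+\beta)-\Xi(\omega_0)-D\Xi(\beta).\]
This is a smooth function of $\beta,\dots,\nabla^4\beta$ which vanishes to second order, so it has weight $y^2$. By \eqref{DXi-u},
\begin{equation}\label{far}
\cF_\eps(X)=-\tfrac1{96}(\cP\psi)\omega_0-\tfrac14dd^c(\Delta-4)\psi+D\Xi(\zeta)-(d\xi)^{1,1}+\cQ(\beta).
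\end{equation}
By \eqref{conjugate}, all the linear terms have weight $y^{5/4}$.

On $U_j$ we drop the index $j$. By \eqref{local} and Lemma~\ref{l:GR},
\[\cF_\eps(X)=\Xi(\omega)-\Xi(\Phi^*\omega_\mu)+2dd^c\psi-(d\xi)^{1,1}.\]
The last two terms are linear, bounded and independent of $\eps$. For $0<\ell\le r_0$, substitute $w=\ell\hat w$ with $\frac12\le|\hat w|\le1$, and put $\hat\psi=\ell^{-2-2\gamma}\psi$. Then
\begin{equation}\label{rescaled}
\omega=\ell^{2c}\big(\hat\omega+\ell^{2\gamma+6\mu}\hat\beta\big),\qquad\hat\omega:=\ell^{-2c}\Phi^*\omega_\mu,\qquad\hat\beta:=dd^c\big(|\hat w|^{12\mu}\hat\psi\big).
\end{equation}
By \eqref{scaling}, and since $2c=2+6\mu$,
\begin{equation}\label{difference}
\Xi(\omega)-\Xi(\Phi^*\omega_\mu)=\ell^{2\gamma-2}\int_0^1D\Xi_{\hat\omega+a\ell^{2\gamma+6\mu}\hat\beta}(\hat\beta)\,da.
\end{equation}
For a $2$-form written in the coordinates $\hat w$, the factor $\ell^{2\gamma-2}$ is exactly the weight of $\cY$. By \eqref{GR}, $\hat\omega$ is a K\"ahler form depending smoothly on $(\hat w,\tau,c,\ell,\ell^{2c})$ up to $\ell=0$. Furthermore, $\ell^{2c}$ is Lipschitz in $c\geq1$ uniformly in $\ell$, and $\ell^{2\gamma+6\mu}\le1$. The three estimates therefore hold uniformly in $\ell$.
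\end{proof}

\begin{lemma}\label{l:inverse}
The operator $D\cF_0(0):\cX\to\cY$ has a bounded right inverse $\mathbb K$. The component $\xi$ of $\mathbb K\Theta$ is co-closed.
\end{lemma}
\begin{proof}
Let $\dot\kappa:=\frac12\sum\chi_j\re\langle\tau_j(w_j),w_j\rangle/(1-|w_j|^2)$. Then
\[D\cF_0(0)X=D\Xi\big(dd^c(\dot\kappa+\psi)+\zeta\big)-\big(d(2d^c\dot\kappa-2d^c\psi+\xi)\big)^{1,1}.\]
Given $\Theta$, we write the solution \eqref{linear-solution} in this form. On $\{|w_j|<3r_0\}$ we have $h=dd^cu_j$, with $u_j$ smooth and depending linearly and boundedly on $h$. The cubic Taylor polynomial of $u-u_j$ at $p_j$ can be written uniquely as
\[H_j+\tfrac12\re\langle\tau_j(w_j),w_j\rangle,\]
where $H_j$ is pluriharmonic and the linear part of $\tau_j$ is Hermitian. Indeed, the monomials of degree $\le3$ which are not pluriharmonic have bidegree $(1,1)$, $(2,1)$ or $(1,2)$. This defines $\tau$, and we put
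\begin{align*}
\psi&:=u-\sum\chi_j(u_j+H_j)-\dot\kappa,\\
\zeta&:=-h+dd^c\sum\chi_j(u_j+H_j),\\
\xi&:=\varsigma-2d^c\dot\kappa+2d^c\psi.
\end{align*}
The cubic Taylor polynomials of $\psi$ vanish, so $\psi\in\cW$. The form $\zeta$ vanishes on each $U_j$. Near $\partial B$ we have $\xi=-\xi'-\frac14d^c(\Delta-4)u$, which has weight $y^{5/4}$. Near $p_j$, $\xi+\xi'$ has weight $r^0$. Thus $\mathbb K\Theta:=(\tau,\psi,\zeta,\xi)$ lies in $\cX$, and Proposition~\ref{p:linear} shows that $\mathbb K$ is a bounded right inverse. Finally, $\xi+\xi'$ is $d^c$ of a function, so $\delta\xi=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main1}}
\begin{proof}[Proof of Theorem~\ref{thm:main1}]
By Lemmas~\ref{l:uniform} and \ref{l:inverse}, for small $\eps$ the map $\Theta\mapsto\Theta-\cF_\eps(\mathbb K\Theta)$ is a contraction of a ball of radius $O(\eps)$ in $\cY$. Let $\Theta$ be its fixed point and $X=\mathbb K\Theta$. Then
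\begin{equation}\label{solution}\cF_\eps(X)=0,\qquad\|X\|\le C\eps.\end{equation}

The K\"ahler metric $\omega$ has local potentials of class $C^{8,\alpha}$ and solves $dd^c\Xi(\omega)=0$. This equation is elliptic, with principal part a multiple of $\Delta_g^4$, so $\omega$ is smooth. We apply this on the rescaled annuli of \eqref{rescaled} and on unit balls near $\partial B$. In both cases the model metric solves the same equation. The difference of the potentials thus solves a homogeneous linear elliptic equation with uniformly smooth coefficients. Consequently, $\hat\psi$ is bounded in every $C^k$ uniformly in $\ell$, and all derivatives of $\omega-\omega_0$ are $O(y)$ near $\partial B$. This gives (1), and also (2) with $w=\Phi_j$.

Next, $\delta\xi=0$, and $(d\xi)^-$ is determined by \eqref{solution}. The operator $\xi\mapsto(\delta\xi,(d\xi)^-)$ is elliptic, so $\xi$ and $\sigma$ are smooth. (The form $\zeta$ is smooth by construction, hence so is $\psi$.) By \eqref{difference}, $\nabla^k\xi=O(r^{2\gamma-3-k})$ near $p_j$ for all $k$.

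It remains to check that $R<0$. Outside the $U_j$ we have $R=-24+O(\eps)$. On $U_j$, let $R_*$ be the scalar curvature of $\Phi_j^*\omega_{\mu_j}$. By \eqref{rescaled} and Lemma~\ref{l:GR},
\[|R-R_*|\le C\eps r^{2\gamma-2},\qquad-R_*\ge C^{-1}(1+\eps r^{-2}).\]
Hence
\begin{equation}\label{ratio}
\Big|\frac R{R_*}-1\Big|\le\frac{C\eps r^{2\gamma}}{r^2+\eps}\le C\eps^\gamma,
\end{equation}
and $R<0$ for small $\eps$.
\end{proof}

\section{Applications to black holes: Proof of Theorem~\ref{thm:main2}}
Throughout this section, $(\g,A)$ is the solution \eqref{lift} defined by \eqref{solution}.

\subsection{The conformal boundary}
We measure tensors on $M$ with the Riemannian metric obtained from \eqref{AdS} by changing the sign of $\cosh^2\!s\,dt^2$. For large $s$, this amounts to measuring their components in the coframe
\begin{equation}\label{static}
ds,\quad e^sdt,\quad e^s\eta_1,\quad e^s\eta_2,\quad e^s\eta_3.
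\end{equation}

\begin{lemma}\label{l:boundary}
Outside the $U_j$, we have $\g-\g_\AdS=O(\eps e^{-s/2})$ and $A-dt=O(\eps e^{-3s/2})$.
\end{lemma}
\begin{proof}
On compact sets this follows from \eqref{solution}. Near $\partial B$, consider the $g_0$-orthonormal coframe
\[\mathbf e^1=ds,\qquad\mathbf e^2=\sinh s\cosh s\,\eta,\qquad\mathbf e^3=\sinh s\,\eta_2,\qquad\mathbf e^4=\sinh s\,\eta_3.\]
The components of $\g-\g_\AdS$ and $A-dt$ in the coframe $(dt,\mathbf e^i)$ are $O(\eps y)$. Relative to \eqref{static}, $\mathbf e^2$ has size $y^{-1/2}$, and the other four forms are bounded. As $y\asymp e^{-2s}$, it suffices to show that the coefficient of $(\mathbf e^2)^2$ in $\g-\g_\AdS$ and the coefficient of $\mathbf e^2$ in $A$ are $O(\eps y^{5/4})$.

Write $\equiv$ for equality modulo terms whose $g_0$-norm is $O(\eps y^{5/4})$. We have $d\log y=-2\tanh s\,\mathbf e^1$, $d^c\log y=-2\sigma_0=-2\tanh s\,\mathbf e^2$ and $dd^c\log y=-4\omega_0$. Since $\psi\in\cW$,
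\[d^c\psi\equiv-2\psi\,\mathbf e^2,\qquad\Delta\psi\equiv4\psi,\qquad\omega-\omega_0\equiv dd^c\psi\equiv-4\psi\,\mathbf e^3\wedge\mathbf e^4.\]
In particular $\Lambda(\omega-\omega_0)\equiv-4\psi$. These relations may be differentiated twice. By \eqref{variations}, $R\equiv-24-64\psi$, and therefore
\[f\equiv1-\tfrac83\psi,\qquad\sigma\equiv\sigma_0+4\psi\,\mathbf e^2,\qquad P\equiv-3\sigma_0-4\psi\,\mathbf e^2.\]
Substituting in \eqref{lift}, the two coefficients in question are, respectively,
\[\equiv\big(\tfrac{16}3-8+\tfrac83\big)\psi=0\qquad\text{and}\qquad\equiv\big(-\tfrac83+4-\tfrac43\big)\psi=0.\qedhere\]
\end{proof}
Thus the conformal boundary is the round $\R\times S^3$, and the boundary gauge field is trivial. In Appendix~\ref{s:appendix} we use the field equations to improve these rates to those of Theorem~\ref{thm:main2}(a).

\subsection{Causality}
\begin{lemma}\label{l:causal}
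For small $\eps$, $dt$ is timelike on $M$.
\end{lemma}
\begin{proof}
Outside the $U_j$, this follows from Lemma~\ref{l:boundary}. By \eqref{lift},
\[\g^{-1}(dt,dt)=-f^{-2}\big(1-f^3|\sigma|_g^2\big),\]
so we must show that $f^{3/2}|\sigma|_g<1$ on $U_j$. Put $\mu=\mu_j$ and $f_*=\Phi_j^*f_\mu$. Below, $o(1)$ denotes a quantity which tends to $0$ with $\eps$, uniformly on $U_j$.

By \eqref{ratio} and \eqref{rescaled}, $f=(1+o(1))f_*$, and $g$ agrees with both $\Phi_j^*g_\mu$ and $r^{6\mu}g_0$ up to a relative error $o(1)$. We claim that
\begin{equation}\label{f-bound}
f_*^{3/2}r^{-3\mu}\le\min\big(1+o(1),\,Cr^3\eps^{-3/2}\big).
\end{equation}
The second bound follows from $f_*\le Cr^{2+6\mu}/\eps$, and it implies the first when $r\le\eps$. When $r\ge\eps$, use $f_*\le1$ and $r^{-3\mu}\le\eps^{-3\mu}=1+o(1)$.

We now estimate the three terms of $\sigma$ in \eqref{local}. By Lemma~\ref{l:GR},
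\[f^{3/2}|\Phi_j^*\sigma_\mu|_g\le|w_j|+o(1).\]
Since $|dt_j|_{g_0}\le|z|+|w_j|$, \eqref{f-bound} gives
\[f^{3/2}|dt_j|_g\le|z|+|w_j|+o(1).\]
Lastly, by \eqref{solution} and \eqref{f-bound},
\[f^{3/2}|\xi-2d^c\psi|_g\le C\eps r^{2\gamma-3}\min(1,r^3\eps^{-3/2})\le C\eps^{\gamma-1/2}.\]
As $\gamma>\frac12$, the sum is at most $|z|+2|w_j|+o(1)$, and we conclude by \eqref{r0}.
\end{proof}

\subsection{The horizons}
Fix $\eps$ and $j$, and write $\mu=\mu_j$, $c=c_j$. Using $\Phi_j$ as a coordinate, identify a punctured neighbourhood of $p_j$ with $\{0<x<x_0\}\times S^3$. Let $\cA^b$ be the space of functions on it which are $O(x^b)$ together with all their derivatives along $x\partial_x$ and $S^3$. Put
\[K:=\mu\big(1+\tfrac34\mu\big),\qquad n:=\frac{3\mu}{4c\sqrt K}.\]
The Gutowski--Reall near-horizon metric is
\begin{equation}\label{NH}
\g_\NH=\frac\mu{4c}\big(2\,dv\,dx-x^2dv^2\big)+K(\eta-nx\,dv)^2+\mu g_\FS.
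\end{equation}

\begin{prop}\label{p:horizon}
There are coordinates $(v,x,z)\in\R\times(0,x_0)\times S^3$, with $\partial_v$ a positive multiple of $\partial_t$, in which the following hold.
\begin{enumerate}
\item The components of $\g-\g_\NH$ in the coframe $(x\,dv,\,dx/x,\,\eta_i)$ lie in $\cA^\gamma$. Those of $(dx/x)^2$ and $(dx/x)\eta_i$ lie in $\cA^{2+\gamma}$.
\item In a suitable gauge, $A$ is a combination of $x\,dv$ and the $\eta_i$ with coefficients in $\R+\cA^\gamma$.
\item $t\to+\infty$ when $x\to0$ with $v$ bounded.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{local}, \eqref{rescaled} and the bounds on $\xi$, the fields $g$, $f$ and $\sigma-dt_j$ differ from $g_\mu$, $f_\mu$ and $\sigma_\mu$ by relative errors $O(r^{2\gamma+6\mu})=O(x^\gamma)$, with all rescaled derivatives. Put $t'=t+t_j$. Then, modulo components in $\cA^\gamma$ in the coframe $(x\,dt',dx/x,\eta_i)$, $\g$ equals
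\begin{multline*}
-\Big(\frac x\mu dt'+\frac{3\mu}2\eta\Big)^2+\mu\Big(\frac{dx^2}{4cx^2}+c\eta^2+g_\FS\Big)\\
=\frac\mu{4c}\Big(\frac{dx^2}{x^2}-x^2dT^2\Big)+K(\eta-nx\,dT)^2+\mu g_\FS,\qquad T:=\frac{2c\,t'}{\mu\sqrt K}.
\end{multline*}
Put $T=v+1/x$, and rotate the Hopf fibres by the angle $n\log x$, so that $\eta+n\,dx/x$ becomes the new $\eta$. This preserves the spaces $\cA^b$ and turns the metric above into \eqref{NH}. We have proved the first half of (1).

We improve the remaining components by iteration. Suppose that $\g(x\partial_x,x\partial_x)$ and $\g(x\partial_x,\cdot)|_{TS^3}$ lie in $\cA^b$, where $b\ge\gamma$ and $b\ne1$. Let $a\in\cA^b$, and let $Y$ be a vector field tangent to $S^3$ with components in $\cA^b$. For small $x$, the map
\[(v,x,z)\longmapsto(v+a/x,\ x,\ \exp_zY)\]
is a diffeomorphism preserving $\partial_v$. It pulls $x\,dv$ back to
\[x\,dv+(x\partial_xa-a)\frac{dx}x+d_{S^3}a,\]
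and it changes all components of $\g$ by elements of $\cA^b$. Modulo $\cA^{b+\gamma}$:
\begin{itemize}
\item $\g(x\partial_x,x\partial_x)$ changes by $\frac\mu{2c}(x\partial_x-1)a$;
\item $\g(x\partial_x,\cdot)|_{TS^3}$ changes by $(K\eta^2+\mu g_\FS)(x\partial_xY,\cdot)$, plus terms in $\cA^b$ depending only on $a$.
\end{itemize}
By integration in $x$, the operators $x\partial_x-1$ and $x\partial_x$ map $\cA^b$ onto itself. We can thus choose first $a$, then $Y$, so that $b$ is replaced by $b+\gamma$. None of $\gamma,2\gamma,3\gamma,\dots$ equals $1$, so finitely many steps give (1). After these steps $T=v+(1+O(x^\gamma))/x$, which gives (3).

Up to an exact form, $A$ initially equals $\frac x\mu dt'-\frac\mu2\eta$ modulo components in $\cA^\gamma$. In the final coframe its components therefore lie in $\R+\cA^\gamma$. The component along $dx/x$ is removed by a gauge function in $\R\log x+\cA^\gamma$. This gives (2).
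\end{proof}

\subsection{Proof of Theorem~\ref{thm:main2}}
\begin{proof}[Proof of Theorem~\ref{thm:main2}]
As $S$ is simply connected, $(\g,A)$ is a supersymmetric solution by Theorem~\ref{thm:reduction}. Part (a) is Proposition~\ref{p:falloff} below. Part (b) follows from $f>0$ and Lemma~\ref{l:causal}.

Let $\mathcal H_j:=\{x=0\}$ in the coordinates of Proposition~\ref{p:horizon}. In the coframe $(dv,dx,\eta_i)$, the metric $\g_\NH$ is smooth and Lorentzian up to $x=0$, and the components of $\g-\g_\NH$ lie in $\cA^\gamma$. We have $\cA^\gamma\subset C^{0,\gamma}\cap W^{1,p}$ for $p<1/(1-\gamma)$, so $\g$ and $A$ extend as stated. The coframe $(x\,dv,dx/x,\eta_i)$ has constant structure coefficients. Hence every scalar polynomial curvature invariant of $\g$ differs from that of $\g_\NH$ by $O(x^\gamma)$. This proves (c).

The tensor induced on $\mathcal H_j$ is $K\eta^2+\mu g_\FS$. Thus $\mathcal H_j$ is null and generated by $\partial_v$, and its sections have area $2\pi^2\mu\sqrt K$. It is degenerate because $\g(\partial_v,\partial_v)=O(x^2)$. The maps $(v,x)\mapsto(v/\ell,\ell x)$ preserve $x\,dv$ and $dx/x$, so the pull-backs of $\g$ converge to $\g_\NH$ as $\ell\to0$.

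Since $\partial_t$ is timelike, every compact path in $S$ lifts to a future-directed timelike curve. By Lemma~\ref{l:boundary}, such a curve can be continued to the conformal boundary once $s$ is large. Finally, $t$ increases along future-directed causal curves in $M$, and $t\to+\infty$ at $\mathcal H_j$ by Proposition~\ref{p:horizon}(3). So no such curve has a past endpoint on $\mathcal H_j$. This proves (d).
\end{proof}

\begin{rmk}\label{r:moduli}
The Killing spinor determines the complex surface $S$. By Hartogs' theorem, a biholomorphism between two punctured balls extends to an automorphism of $B$. Hence configurations of points which are not congruent under $PU(2,1)$ give non-isomorphic supersymmetric structures. For $N\ge3$, the positions and the horizon areas thus provide $5N-8$ effective parameters. If the $p_j$ do not lie on one complex line, then $S$ has only finitely many automorphisms.
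\end{rmk}

\appendix
\section{The fall-off at infinity}\label{s:appendix}
Let $\cE^b$ be the space of $\partial_t$-invariant tensors near infinity whose components in the coframe \eqref{static} are $O(e^{-bs})$, together with all their derivatives along $\partial_s$ and $S^3$. We first show that the bounds of Lemma~\ref{l:boundary} can be differentiated.

\begin{lemma}\label{l:conormal}
We have $\g-\g_\AdS\in\cE^{1/2}$ and $A-dt\in\cE^{3/2}$.
\end{lemma}
\begin{proof}
Let $\cD^\nu$ be the space of distributional tensors on $B$ which are smooth near $\partial B$, with all covariant derivatives $O(y^\nu)$ there. Let $\Theta$ be the fixed point found in the proof of Theorem~\ref{thm:main1}, and let $\xi',h,u,\beta,\varsigma$ be the data attached to it by Proposition~\ref{p:linear}. Near $\partial B$ we have
\[\psi=u,\qquad\omega=\omega_0+\beta,\qquad\sigma=\sigma_0+\varsigma,\qquad\Theta=-\cQ(\beta),\]
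the last by \eqref{far}. We showed that $\beta\in\cD^1$, so $\Theta\in\cD^2$.

Let $\cL^k$ stand for any product of $k$ Lie derivatives along Killing fields $Z\in\mathfrak u(2)$. We prove by induction that $\cL^k\Theta\in\cD^{5/4}$. Assume this up to order $k$. The formulae defining $\xi',h,u$ are $U(2)$-equivariant, and by Lemma~\ref{l:Green} they make sense on $\cD^{5/4}$. Hence
\begin{equation}\label{induction}
\cL^k\xi',\ \cL^kh\in\cD^{5/4},\qquad\cL^ku\in\cD^1,\qquad d(\cL^ku/y)\in\cD^{1/4}.
\end{equation}
In particular $\cL^k\beta\in\cD^1$. Each $Z$ lies in $\cD^{-1}$ and satisfies $Zy=0$. So \eqref{induction} implies that $\cL^{k+1}u$ and $\cL^{k+1}h$ lie in $\cD^{1/4}$, and hence so does $\cL^{k+1}\beta$. By the chain rule, $\cL^{k+1}\cQ(\beta)$ is the sum of $D\cQ_\beta(\cL^{k+1}\beta)$ and of terms with at least two factors $\cL^i\beta$, $i\le k$. The first term lies in $\cD^{1+1/4}$, because $\cQ$ vanishes to second order. The others lie in $\cD^2$. This completes the induction.

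Thus \eqref{induction} holds for all $k$, and the estimates in the proof of Lemma~\ref{l:boundary} persist after applying $\cL^k$ and covariant derivatives. The coframe $(\mathbf e^i)$ is $SU(2)$-invariant and parallel along radial geodesics, so the lemma follows.
\end{proof}

\begin{prop}\label{p:falloff}
After a change of coordinates and of gauge near infinity, $\g-\g_\AdS\in\cE^4$ and $A\in\cE^3$.
\end{prop}
\begin{proof}
We follow the Fefferman--Graham argument \cite{FG}, gaining $\frac13$ in the decay rate at each step. A prime denotes $\partial_s$, and the indices $i,j$ refer to coordinates on $\R\times S^3$. We first replace $A$ by $A-dt$.

Suppose $A\in\cE^a$ with $\frac32\le a<3$. Integrating $A(\partial_s)$ from $s=\infty$, we may assume $A(\partial_s)=0$. In the Maxwell equation, the terms involving $\g-\g_\AdS$, tangential derivatives or $F\wedge F$ all gain at least a factor $e^{-s/2}$. Hence
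\[A_i''+2A_i'=O(e^{(1-a-1/3)s}),\]
with all derivatives. As $A_i\to0$, we get $A\in\cE^{\min(a+1/3,\,3)}$, provided that $a+\frac13\ne3$. Starting from $a=\frac32$, this exception never occurs, and we reach $A\in\cE^3$. The right-hand side of the Einstein equation then lies in $\cE^6$.

Suppose now $\g-\g_\AdS\in\cE^b$ with $\frac12\le b<4$. Write $\g_\AdS=ds^2+\mathbf q_0(s)$. For a vector field $V$,
\[(\cL_V\g_\AdS)_{ss}=2(V^s)',\qquad(\cL_V\g_\AdS)_{si}=(\mathbf q_0)_{ij}(V^j)'+\partial_iV^s.\]
Integrating from $s=\infty$, we find $V\in\cE^b$ for which these expressions cancel the corresponding components of $\g-\g_\AdS$. The time-one flow of $V$ preserves all the spaces $\cE^a$, and it changes $\g$ by $\cL_V\g_\AdS$ modulo $\cE^{2b}$. We may thus assume that, modulo $\cE^{2b}$,
\[\g=ds^2+\mathbf q,\qquad\mathbf q=\mathbf q_0({\rm Id}+E),\qquad E\in\cE^b.\]
Put $L=\frac12\mathbf q^{-1}\mathbf q'$. The normal and tangential parts of the Ricci endomorphism of $ds^2+\mathbf q$ are, respectively,
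\[-\tr L'-\tr L^2\qquad\text{and}\qquad{\rm Ric}(\mathbf q)-L'-(\tr L)L.\]
Write $\equiv$ for equality modulo $\cE^{b+1/3}$. We have ${\rm Ric}(\mathbf q)\equiv{\rm Ric}(\mathbf q_0)$ and $L\equiv L_0+\frac12E'$, where $L_0={\rm Id}+O(e^{-2s})$ corresponds to $\mathbf q_0$. The Einstein equation therefore gives
\[\tr E''+2\tr E'\equiv0,\qquad E''+4E'+(\tr E'){\rm Id}\equiv0.\]
Comparing the first relation with the trace of the second yields $\tr E'\equiv0$, and hence $E''+4E'\equiv0$. As $E\to0$, we get $E\in\cE^{\min(b+1/3,\,4)}$, provided that $b+\frac13\ne4$. Starting from $b=\frac12$, this exception never occurs, and finitely many steps give the claim.
\end{proof}

\end{document}
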